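\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\bx}{\mathbf x}
\newcommand{\bd}{\mathbf d}
\newcommand{\fs}{\mathfrak s}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sing}{\operatorname{sing}}

\begin{document}
\title{Singular Sets of Special Lagrangians near Cylindrical Tangent Cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

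\begin{abstract}
We prove that special Lagrangian currents in $\C^3$ have no fractal singularities of multiplicity one. Apart from a countable set, and the points where some tangent cone has higher multiplicity, the singular set consists of real-analytic arcs along which smooth sheets cross. This follows from a dichotomy in $\C^{n+1}$, $n\geq2$, at a point with tangent cone $C\times\R$, where $C$ is a union of $m$ transverse planes. Either the point is isolated among the points of density at least $m$, or the current splits into $m$ smooth sheets through an analytic arc. No symmetry or exactness is assumed.
\end{abstract}

\maketitle

\section{Introduction}

Special Lagrangian submanifolds are calibrated \cite{HL}, so their weak limits are area-minimizing integral currents. To compactify their moduli spaces, one has to know what the singularities of these limits look like. By Almgren's theorem \cite{Alm}, the singular set of a special Lagrangian $3$-fold has dimension at most one, and one expects it to be made of points and curves. The dimension bound does not give this. Almgren asked whether an area-minimizing current can have a Cantor set of singularities \cite[Problem 5.4]{Bro}.

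In smooth ambient metrics it can: Liu \cite{Liu} found calibrated examples, already of dimension three. Simon \cite{Sim23} found stable minimal hypersurfaces with an arbitrary closed singular set, again in smooth metrics. The Euclidean and real-analytic cases are open; see \cite[Remark 4]{Liu} and the discussions in \cite{MP,HS}.

The question leads to cylindrical tangent cones $C\times\R$, which appear wherever singular points of equal density accumulate. For special Lagrangians, uniqueness of such cones was proved by Collins and Li \cite{CL} for certain $C$ with connected link, and by Li \cite{Li} for a class of cones in $\C^3$ that includes a pair of planes. When the link of $C$ is connected and $C$ is stable, Ye \cite{Ye2} showed that an exact special Lagrangian keeps the whole line of singularities. When $C$ is a union of planes, the line can disappear. Ye \cite{Ye1} constructed isolated singularities in which two sheets are joined, at position $u$ along the line, by a Lawlor neck of radius $|u|^a$. Earlier, Joyce \cite{Joy} had found $U(1)$-invariant examples in $\C^3$. If the radius of such a neck could be prescribed freely, one could pinch it along a Cantor set. We show that this is impossible.

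\subsection{Main result}

Throughout the paper $n\geq2$, $m\geq 2$, and $P_1,\dots,P_m\subset\C^n$ are pairwise transverse special Lagrangian planes. We put $\Pi_i=P_i\times\R\subset\C^{n+1}$ and $\cC=\sum_i[\Pi_i]$. We say that a special Lagrangian current $Y$ \emph{splits along an arc} at $0$ if, near $0$, it is a sum $\sum_{i=1}^m[M_i]$ of smooth special Lagrangian submanifolds, any two of which meet exactly in one common real-analytic arc through $0$. We write $\Theta(p)$ for the density of $Y$ at $p$.

\begin{theorem}\label{thm:main}
Let $Y$ be a special Lagrangian current near $0\in\C^{n+1}$. Suppose that there are points $p_\nu\to0$, $p_\nu\neq0$, with $\Theta(p_\nu)\geq m$ and $|p_\nu|^{-1}Y\to\cC$. Then $Y$ splits along an arc at $0$.

In particular, if $\cC$ is the unique tangent cone of $Y$ at $0$, then either $0$ is an isolated point of $\{\Theta\geq m\}$, or $Y$ splits along an arc at $0$.
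\end{theorem}

Both alternatives occur, the first in the examples of \cite{Joy,Ye1}. In $\C^3$, every singular cylindrical cone of multiplicity one has the form $\cC$. This gives a global statement.

\begin{theorem}\label{thm:3folds}
Let $Y$ be a special Lagrangian current in an open subset of $\C^3$. Let $\mathcal B$ be the set of points at which some tangent cone does not have multiplicity one. Then $Y$ splits along an arc at all but countably many points of $\sing Y\setminus\mathcal B$.

In particular, $\sing Y\setminus\mathcal B$ is a countable union of points and real-analytic arcs. It is either countable or contains such an arc, and its Hausdorff dimension is never strictly between $0$ and $1$.
\end{theorem}

Near a pair of planes, the set $\mathcal B$ plays no role.

\begin{corollary}\label{cor:pair}
Suppose that $Y\subset\C^3$ has multiplicity one, and that one of its tangent cones at $0$ is a pair of planes meeting along a line. Then near $0$ either $Y$ splits along an arc, or $\sing Y$ is countable.
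\end{corollary}

The analytic content of Theorem \ref{thm:main} is a strong unique continuation principle. It says, for instance, that the radius $|u|^a$ in \cite{Ye1} cannot be replaced by $e^{-1/u^2}$.

\begin{theorem}\label{thm:sucp}
Let $\cC$ be the unique tangent cone of $Y$ at $0$. Suppose that for every $l$ there are smooth submanifolds $M^l_1,\dots,M^l_m$ with $T_0M_i^l=\Pi_i$, containing a common regular curve through $0$, such that $\operatorname{dist}(x,\bigcup_iM_i^l)=O(|x|^l)$ on $\operatorname{spt}Y$. Then $Y$ splits along an arc at $0$.
\end{theorem}

\subsubsection{Relation to earlier work}

The closest result is due to Joyce \cite[\S8]{Joy}. For his $U(1)$-invariant $3$-folds, he showed that either the singularities are isolated, or the $3$-fold is a union of two smooth ones meeting in a curve. His proof uses the reduction to a nonlinear Cauchy--Riemann equation in the plane, which is not available without symmetry.

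For minimal hypersurfaces, Sz\'ekelyhidi \cite{Sze} proved strong unique continuation at certain cylindrical cones: a hypersurface that approaches the cone to infinite order is the cone. There the comparison object is given in advance. In Theorem \ref{thm:sucp} the sheets and the curve are known only as formal series, and their convergence is part of the conclusion.

\begin{remark}
We prove nothing at the points of $\mathcal B$, which include branch points. We also do not show that the countable set in Theorem \ref{thm:3folds} is locally finite.
\end{remark}

\subsection{Overview of the proof}

\subsubsection{First attempt}
Suppose that the necks of $Y$ have radius at most $\delta$. Replacing them by smooth sheets makes an error of order $\delta^n$. The failure of the new sheets to have a common point in the slice $u$ is an analytic function $a(u)$, which we call the mismatch. It nearly vanishes at points of density $m$, so one would like to conclude that $a=0$. However, $a$ depends on the ball in which the replacement is made. The necks act as sources on the sheets, and no single analytic function is available.

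\subsubsection{The mismatch controls the necks}
We show that $\delta^2$ can change along the axis only at a rate bounded by $a$, up to an error from the curvature of the sheets. When $n=2$ this rate improves by a factor $|\log\delta|^{-1/2}$. So the sources, of strength $\delta^n$, are always weaker than the mismatch that produces them. The gain is a power when $n\geq3$, and only logarithmic in $\C^3$. It suffices to show that accumulating points of density $m$ force $\delta(u)$ to vanish to infinite order.

\subsubsection{Removing the necks}
We then remove the sources one layer at a time and continue the mismatch to complex $u$. A contour integral turns a bound of order $j$ on the necks into a bound of order $2j$ on a slightly shorter interval. The losses in length are summable, so the necks vanish on an interval.

Section \ref{sec:prelim} collects preliminaries. Section \ref{sec:necks} proves the local estimates for necks, and Section \ref{sec:order} derives vanishing to infinite order. Section \ref{sec:remove} contains the unique continuation argument and the proofs of the main theorems.

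\subsection{Notations}
\begin{itemize}
\item We put $N=n+1$ and use coordinates $(z,u+iv)\in\C^n\times\C$. The \emph{axis} is the line spanned by $e=\partial_u$. A \emph{slice} is a level set of $u$.
\item Each $\Pi_i$ is identified with $\R^N$, with coordinates $x=(y,u)$. The orthogonal projection onto $\Pi_i$ is $\pi_i$.
\item We write $Y_{q,\rho}=\rho^{-1}(Y-q)$. Balls are $B_\rho$, and $D_\rho\subset\C$ is a disc.
\item Constants $C,c>0$ depend only on $\cC$ and on constants fixed earlier.
\end{itemize}

\section{Preliminary results}\label{sec:prelim}

\subsection{Special Lagrangian currents}

A special Lagrangian current is a locally integral $N$-current without boundary, calibrated by the real part of the holomorphic volume form. It is stationary. Weak convergence of such currents implies convergence as varifolds. By Allard's theorem, the convergence is smooth near regular points of multiplicity one of the limit. We refer to \cite{Sim83} for these facts and those below.

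Fix a smooth function $\phi_0\geq0$ that is constant on $[0,\frac12]$, strictly decreasing on $[\frac12,1]$ and zero on $[1,\infty)$. Put
\[
\Theta(q,\rho)=\rho^{-N}\int_Y\phi_0(|x-q|/\rho),
\]
normalized so that planes have density one. This is nondecreasing in $\rho$. If it is constant for $\rho\geq\rho_0$, then $Y$ is conical outside $B_{\rho_0}(q)$.

We write $\nabla$ for the tangential gradient and $\Delta_YV=\tr_{TY}D^2V$. For compactly supported $\varphi$ and $x\in\operatorname{spt}Y$, stationarity and the weighted monotonicity formula give
\begin{equation}\label{eq:riesz}
\int_Y\nabla V\cdot\nabla\varphi=-\int_Y\varphi\,\Delta_YV,\qquad
|\varphi(x)|\leq C\int_Y\frac{|\nabla\varphi(x')|}{|x-x'|^{n}} .
\end{equation}
Let $H^1$ be the completion of the Lipschitz functions in the usual norm on $Y$. Given a mass bound, the Michael--Simon inequality and Moser iteration show that $V\in H^1$ with $|\Delta_YV|\leq\alpha$ weakly satisfies
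\begin{equation}\label{eq:moser}
\sup_{B_2}|V|\leq C\big(\alpha+\|V\|_{L^1(Y\cap B_3)}\big).
\end{equation}
Finally, $J$ exchanges tangent and normal spaces. So for a constant vector $\xi$,
\begin{equation}\label{eq:tilt}
|\nabla\,\omega(\xi,\cdot)|=|\xi^\perp|.
\end{equation}
The use of this identity near cylindrical cones goes back to \cite{CL}.

\subsection{Configurations of smooth sheets}

The graph $\{x+J\nabla h(x)\}$ over $\Pi_i$ is special Lagrangian when $F(D^2h)=0$. Here
\[
F(S)=\im\det(I+iS)=\tr S-Q(S),
\]
and $Q$ is a polynomial with $Q(S)=O(|S|^3)$. We use the same polynomial for complex-valued $h$. Solutions with small Hessian extend holomorphically to a complex neighborhood of uniform width, with uniform interior bounds \cite{Mor}. The same holds for solutions of the linearized equation and for differences of solutions.

Fix a small $\tau_0$. A \emph{configuration} on $B_\rho$ is a tuple $h=(h_1,\dots,h_m)$ of solutions with $\rho^{-1}|\nabla h_i|+|D^2h_i|\leq\tau_0$. Let $M_i$ be the corresponding graphs. By transversality, the projections to $\C^n$ of the $u$-slices of $M_1$ and $M_2$ meet in one point. Let $\gamma(u)\in M_1$ be the point above it.

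\begin{definition}
The curve $\gamma$ is the \emph{axis} of $h$. The \emph{mismatch} $a[h]=(a_1,\dots,a_m)$ is defined by
\[
\gamma(u)=x_i(u)+J\nabla h_i(x_i(u))+Ja_i(u),\qquad x_i=\pi_i\gamma .
\]
\end{definition}

Thus $a(u)=0$ exactly when all the sheets pass through $\gamma(u)$. Translating the sheets only shifts the variable $u$. Dilating them by $L$ replaces $a$ by $La(\cdot/L)$. We fix $K\geq20$ so large that the mismatch of any configuration on $B_K$ is holomorphic on $D_5$, with
\begin{equation}\label{eq:alip}
\sup_{D_5}|a[h]-a[h']|\leq C\|\nabla h-\nabla h'\|_{L^1(B_K)} .
\end{equation}

\subsection{Continuation in the axial variable}

A nearly flat solution on a thin slab can be continued much farther in $\im u$ than the width of the slab. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:ext}
For every $\Lambda\geq1$ there are $\epsilon_\Lambda,c,C>0$ with the following property. Let $h$ be a complex-valued solution on $Z=\{|y|<10\Lambda,\ |u|<1\}$ with $|D^2h|\leq\epsilon\leq\epsilon_\Lambda$. Then $h$ continues holomorphically to a neighborhood of
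\[
\{(y,is):y\in\C^n,\ |y|\leq c,\ |s|\leq2\Lambda\},
\]
and $|D^2h|\leq C\epsilon$ there. A solution $\phi$ of the linearized equation continues to the same set, with $|\nabla\phi|\leq C\sup_Z|\nabla\phi|$.
\end{lemma}

Let $\cR(t)=\{\zeta:|\im\zeta|\leq\Lambda(t-|\re\zeta|)\}$, a tall rhombus.

\begin{corollary}\label{cor:rhombus}
Let $0<\lambda\leq t\leq1$. Let $h$ be a tuple of real solutions on $B_{100\Lambda}\cap\{|u|<t+\lambda\}$ with $|\nabla h|+|D^2h|\leq\epsilon_*$, where $\epsilon_*$ is small in terms of $\Lambda$. Then $a[h]$ is holomorphic on $\cR(t)$, with $|a[h]|\leq C$. This remains true for complex solutions within $\epsilon_*\lambda$ of $h$ in $C^2$, and holomorphic dependence on parameters is preserved.

If $\phi$ solves the linearized equations and $d=\frac12(t+\lambda-|\re\zeta|)$, then
\[
|Da[h]\phi\,(\zeta)|\leq C\sup\{|\nabla\phi(y,u)|:|y|\leq20\Lambda,\ |u-\re\zeta|\leq d\}.
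\]
\end{corollary}

\begin{proof}
Apply Lemma \ref{lem:ext} at scale $d$ to each $h_i$, centered at $x_i(\re\zeta)$. Along the vertical segment to $\zeta$, the implicit function theorem continues $\gamma$, and $\gamma'=e+O(C\epsilon_*)$. Hence $x_i$ stays in the region supplied by the lemma. The variation $Da[h]\phi$ is a combination of the vectors $\nabla\phi_i(x_i(\zeta))$ with bounded holomorphic coefficients. Dependence on parameters follows from Vitali's theorem.
\end{proof}

\subsection{Thin currents}

Let $\bd(Y,Y')$ be the supremum of $|Y(\varphi)-Y'(\varphi)|$ over forms supported in $B_{10}$ with $\|\varphi\|_{C^1}\leq1$. Fix $\tau\ll\tau_0/K$. Choose $\eta>0$ so that $\bd(Y,\cC)\leq\eta$ implies the following: in $B_9$, at distance at least $\tau$ from the axis, $Y$ consists of $m$ graphs over the $\Pi_i$ with $C^5$ norm at most $\tau$.

\begin{definition}
A pair $(q,\rho)$ is \emph{good} if $\bd(Y_{q,\rho},\cC)\leq\eta$. The current $Y$ is \emph{$\delta$-thin in $B_R$} if $(0,R)$ is good and each slice with $|u|\leq2R$ contains a point $q(u)\in B_{3R}$ such that $(q(u),\rho)$ is good for all $\delta<\rho\leq R$. Other centers are treated by translation.

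When $Y$ is close to $\cC$ in a large ball, its \emph{neck radius} $\delta(u)$ is the least $\delta\geq0$ for which the slice $u$ contains a point $q(u)\in\overline B_1(ue)$ such that $(q(u),\rho)$ is good for all $\delta<\rho\leq1$.
\end{definition}

Suppose $Y$ is $\delta$-thin in $B_R$. Comparing good balls at successive dyadic scales gives
\[
|q(u)-q(u')-(u-u')e|\leq C\tau\max(\delta,|u-u'|).
\]
So the points $q(u)$ lie within $C\delta$ of a $C\tau$-Lipschitz graph $\gamma_0$ over the axis. We write $r$ for the distance to $\gamma_0$, or to $\pi_i\gamma_0$ when working in $\Pi_i$, and put $\bar r=r+\delta$.

Where $r\geq C\delta$, the current consists of graphs $x+Jg_i(x)$ of closed $1$-forms $g_i$. They satisfy
\[
F(\nabla g_i)=0,\qquad|\nabla^kg_i|\leq C\tau r^{1-k}\quad(1\leq k\leq5),
\]
and each graph comes within $C\delta$ of every $q(u)$. By monotonicity, every ball of radius $\rho$ has mass at most $C\rho^N$. Hence
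\begin{equation}\label{eq:mass}
\|Y\|\big(\{r\leq\rho\}\cap B_{\rho'}(x)\big)\leq C\rho^n\rho'\qquad(\rho\leq\rho').
\end{equation}
We make no assumption on the regularity or topology of $Y$ inside the tube $\{r\leq C\delta\}$.

\section{Estimates for the necks}\label{sec:necks}

In this section $Y$ is $\delta$-thin in $B_{10K}$, and $\delta$ is small.

\subsection{Filling in the necks}

\begin{proposition}\label{prop:fill}
There is a configuration $h$ on $B_{2K}$ such that $\beta_i=g_i-\nabla h_i$ satisfies
\begin{equation}\label{eq:fill}
|\nabla^k\beta_i|\leq C_0\,\delta^nr^{1-n-k}\qquad(r\geq C_0\delta,\ 0\leq k\leq4).
\end{equation}
\end{proposition}

We call such an $h$ a \emph{$\delta$-filling}. It is also a $\delta'$-filling for $\delta'\geq\delta$.

\begin{proof}
We drop the index $i$. The case $\delta=0$ follows by taking a limit, so let $\delta>0$.

\textbf{Step 1: extension across the tube.} If $n\geq3$, put $\vartheta=0$. If $n=2$, the form $g$ has a period $P$ around the tube, with $|P|\leq C\tau\delta^2$. Extend $\pi_i\gamma_0$ to a Lipschitz graph over the whole axis. Let $\vartheta$ be its Biot--Savart field with period $P$, cut off where $r\leq\delta$. Then $|\nabla^k\vartheta|\leq C\tau\delta^2\bar r^{-1-k}$.

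In both cases $g-\vartheta$ is exact outside the tube. Patching its potential with affine functions at scale $\delta$ gives a function $f$ on $B_{5K}$ with $|D^2f|\leq C\tau$, such that $\tilde g=\nabla f+\vartheta$ equals $g$ for $r\geq C\delta$.

Cut off $Q$ outside a small ball, so that it has a small Lipschitz constant, and let $F$ act on the symmetric part of a matrix. Then $F(\nabla\tilde g)$ is bounded and supported in the tube.

\textbf{Step 2: a first approximation.} We solve
\[
\Delta w=\mathbf 1_{B_{5K}}\big(F(D^2f)+Q(D^2f)-Q(D^2f-D^2w)\big)
\]
by the Newtonian potential. The operator $D^2\Delta^{-1}$ is bounded on $L^{3/2}$. By \cite{Pee} it is also bounded on the Morrey space whose squared norm is $\sup_{x,\rho}\rho^{-1}\int_{B_\rho(x)}|\cdot|^2$. We have $|F(D^2f)|\leq C(\mathbf 1_{\{r\leq C\delta\}}+|\nabla\vartheta|)$. So a contraction in the intersection of these spaces gives
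\begin{equation}\label{eq:morrey}
\|w\|_{W^{2,3/2}(B_{5K})}\leq C\delta^{2n/3},\qquad\int_{B_\rho(x)}|D^2w|^2\leq C\delta^n\rho .
\end{equation}

The function $h_0=f-w$ satisfies $F(D^2h_0)=0$. Its difference quotients solve linear equations with coefficients uniformly close to the identity. The Calder\'on--Zygmund estimate therefore gives $h_0\in W^{3,2N}_{\rm loc}$, with $|D^2h_0|\leq C\tau$ in the interior. So $h_0$ is a smooth solution of the original equation.

\textbf{Step 3: the sharp estimate.} Let $\cL=F^{pq}(D^2h_0)\partial_p\partial_q$. Expanding $F(\nabla\tilde g)$ about $D^2h_0$ and using \eqref{eq:morrey} gives, on $B_{4K}$,
\[
\cL w=\mathfrak m-\partial_p(F^{pq}\vartheta_q),\qquad\int_{B_\rho(x)}|\mathfrak m|\leq C\delta^n\rho .
\]
Let $w_1$ be the potential of a cutoff of the right side, formed with the Green function of $\cL$. The gradient of this kernel is $O(|x-x'|^{-n})$, and its mixed second derivatives are $O(|x-x'|^{-N})$.

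Fix $x$ with $\rho=r(x)\geq C\delta$. The form $\vartheta$ is smooth at scale $\rho$ near $x$, and $\int_{B_R(x)}|\vartheta|\leq C\delta^2R^2$. Summing over dyadic annuli about $x$ shows that the mean of $|\nabla w_1|$ over $B_{\rho/2}(x)$ is at most $C\delta^n\rho^{1-n}$.

On $B_{3K}$, the difference $w-w_1$ solves $\cL(w-w_1)=0$ and has size $O(\delta^{2n/3})$. The implicit function theorem gives an exact solution
\[
h=h_0+(w-w_1)+O(\delta^{4n/3})
\]
on a slightly smaller ball. Outside the tube, $\beta=\vartheta+\nabla w_1+O(\delta^{4n/3})$, so \eqref{eq:fill} holds in the mean with $k=0$. There $\beta$ is closed and solves a linear elliptic equation whose coefficients are smooth at scale $r$. Interior estimates finish the proof.
\end{proof}

\begin{remark}\label{rmk:fill}
We record three consequences. Put $\epsilon=\sup_{B_K}|D^3h|$.
\begin{enumerate}
\item The axis $\gamma$ lies within $C\delta$ of $\gamma_0$, and $|a(u)|\leq C\delta$ for real $u$.
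\item Two configurations satisfying \eqref{eq:fill} have gradients that differ by $O(\delta^n)$ in $L^1$. Indeed, $r^{1-n}$ is integrable, and in the tubes the gradients differ by $O(\delta)$. By elliptic estimates the difference is $O(\delta^n)$ in every $C^k$ on a smaller ball.
\item Let $|q|\leq2$ and $r(q)\leq C\delta$. Let $\cC_q$ be the sum of the planes that are graphs of the linear maps $D^2h_i(\pi_iq)$. For $\delta\leq\rho\leq1$,
\[
\bd(Y_{q,\rho},\cC_q)\leq C(\delta/\rho+\epsilon\rho),\qquad
\bd(Y_{q,\rho},\cC)\leq C\big(\delta/\rho+\sup_{B_K}|D^2h|\big).
\]
\end{enumerate}
\end{remark}

\subsection{Propagation along the axis}

Let $h$ be a $\delta$-filling with $\delta>0$. Let $\|a\|$ be the Hardy space norm of $a=a[h]$ on $D_4$. Put $c_\delta=\log(1/\delta)$ if $n=2$, and $c_\delta=1$ if $n\geq3$. Define
\begin{equation}\label{eq:E}
\alpha=\|a\|+\delta^n,\qquad\cE=\alpha\,\delta^{-2}c_\delta^{-1/2}+\epsilon\,c_\delta^{1/2}.
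\end{equation}

\begin{proposition}\label{prop:propagate}
Let $0<\theta\leq1$. Suppose $|q|\leq2$, $|u(q)|\leq1$ and $\Theta(q,\theta\delta)\geq\frac32$. Then each slice with $|u|\leq1$ contains a point $q'\in B_2$ with
\[
\Theta(q',\theta\delta)\geq\Theta(q,\theta\delta)-C\theta^{-N}\cE .
\]
\end{proposition}

\begin{proof}
Away from the tube, a ball of radius $\delta$ meets at most one sheet, and that sheet has small slope. Hence $q$ lies within $C\delta$ of $\gamma$. We first bound the normal part of $\gamma'$ on a tube $\mathcal T=\{r\leq C\delta\}\cap B_{3/2}$.

\textbf{Step 1: an almost harmonic function.} On $B_4$, the derivatives of $h$ of order at least three and those of $\gamma$ of order at least two are $O(\epsilon)$. Put
\[
V_0(x)=\omega\big(\gamma'(u),x-\gamma(u)\big),\qquad u=u(x).
\]
Then $DV_0=\omega(\gamma',\cdot)+O(\epsilon\bar r)$, and the higher derivatives of $V_0$ are $O(\epsilon)$.

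Regard $V_0|_{M_i}$ as a function of $(y,u)\in\Pi_i$. Its value at $x_i(u)$ is linear in $a_i$. Since $M_i$ is Lagrangian and $\gamma'-Ja_i'$ is tangent to it, its $y$-gradient at $x_i(u)$ is linear in $a_i'$. So its first-order Taylor polynomial in $y$ about $x_i(u)$ is $O(\alpha)$ in $C^2$. The remainder $\Psi_i$ is $O(\epsilon)$ in $C^4$ and vanishes to second order along $x_i$.

Choose cutoffs $\chi_i$ with $|D^k\chi_i|\leq C\bar r^{-k}$, such that for $r\geq C\delta$ the function $\chi_i$ is one near the $i$th sheet and zero near the others. Put
\[
V=V_0-\sum_i\chi_i\,\Psi_i\circ\pi_i .
\]
Then $|D^2V|\leq C\epsilon$. By \eqref{eq:tilt},
\begin{equation}\label{eq:tiltV}
|\gamma'(u)^\perp|\leq|\nabla V|+C\epsilon\delta\quad\text{on }\mathcal T.
\end{equation}
We have $|V|\leq C(\alpha+|\beta_i|)$ on the sheets and $|V|\leq C\delta$ in the tube. Hence $\|V\|_{L^1(Y\cap B_3)}\leq C\alpha$.

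On the $i$th sheet, $\Delta_YV$ is a smooth function of $(x,g_i,\nabla g_i)$, of size $O(\epsilon)$ in $C^2$. Replacing $g_i$ by $\nabla h_i$ turns it into the Laplacian on $M_i$ of the Taylor polynomial above, which is $O(\alpha)$. Therefore
\[
\Delta_YV=k_i\cdot\nabla\beta_i+O\big(\alpha+\epsilon|\beta_i|+\epsilon|\nabla\beta_i|^2\big),\qquad\|k_i\|_{C^1}\leq C\epsilon .
\]
We write the first term as a divergence, cut off at $r\sim\delta$, and use $|\Delta_YV|\leq C\epsilon$ in the tube. With \eqref{eq:fill}, this gives on $Y\cap B_3$
\[
\Delta_YV=\operatorname{div}_Y\mathbf F+G+O(\alpha),
\]
where
\[
|\mathbf F|\leq C\epsilon\delta^n\bar r^{1-n},\qquad|G|\leq C\epsilon\big(\delta^n\bar r^{1-n}+(\delta/\bar r)^{2n}\big).
\]

\textbf{Step 2: the energy in the tube.} Summing over dyadic annuli with \eqref{eq:mass} gives
\[
\int_Y\frac{|G(x)|}{|x-x'|^{n}}\leq C\epsilon\delta^n\bar r(x')^{1-n},\qquad
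\int_{Y\cap B_3}\big(\delta^n\bar r^{1-n}\big)^2\leq C\delta^{n+2}c_\delta .
\]
Put $E=\epsilon\delta^{1+n/2}c_\delta^{1/2}$. By \eqref{eq:riesz} and Fubini's theorem, for $\varphi$ supported in $B_3$,
\[
\Big|\int_Y(G\varphi-\mathbf F\cdot\nabla\varphi)\Big|\leq CE\,\|\nabla\varphi\|_{L^2}.
\]
So there is $V_2\in H^1$, with zero boundary values, such that $\Delta_YV_2=\operatorname{div}_Y\mathbf F+G$ and $\|V_2\|_{H^1}\leq CE$. The function $V_1=V-V_2$ satisfies $|\Delta_YV_1|\leq C\alpha$. By \eqref{eq:moser}, $|V_1|\leq C(\alpha+E)$ on $B_2$.

There is a cutoff $\chi$, supported in $B_2$ and equal to one on $\mathcal T$, with
\[
\int_Y(|\nabla\chi|^2+\chi^2)\leq C\delta^{n-2}/c_\delta .
\]
For $n\geq3$ we cut off at $r\sim\delta$. For $n=2$ we cut off logarithmically between $r=C\delta$ and $r=\delta^{1/2}$. Testing with $\chi^2V_1$ gives
\[
\int_{\mathcal T}|\nabla V_1|^2\leq C(\alpha+E)^2\delta^{n-2}/c_\delta .
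\]
Together with \eqref{eq:tiltV} and the bound for $V_2$, this yields
\begin{equation}\label{eq:tube}
\|\gamma'^{\perp}\|_{L^2(\mathcal T)}\leq C\delta^{1+n/2}\cE .
\end{equation}

\textbf{Step 3: the density.} Let $q_u=q+\gamma(u)-\gamma(u(q))$ and $\rho=\theta\delta$. By stationarity, the tangential part of the constant vector $\gamma'(u)$ does not contribute to the derivative of $\Theta(q_u,\rho)$. Hence
\[
\Big|\frac d{du}\Theta(q_u,\rho)\Big|\leq C\rho^{-N-1}\int_{Y\cap B_\rho(q_u)}|\gamma'(u)^\perp| .
\]
We integrate in $u$, noting that $\gamma'$ varies by $O(\epsilon\rho)$ across each ball. The tube has mass $O(\delta^n)$. So Cauchy--Schwarz and \eqref{eq:tube} bound the total change by $C\rho^{-N}\delta^{n+1}\cE=C\theta^{-N}\cE$.
\end{proof}

The next proposition turns a lower density bound into a smaller neck radius. It is a graphical extension argument of the kind used in \cite{CL,Li}.

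\begin{proposition}\label{prop:shrink}
There is $\epsilon_1>0$, and for each $\theta\in(0,1)$ there are $\theta',\xi\in(0,\frac12)$, with the following property. Suppose that $0<\delta\leq\xi$, that $|D^2h|\leq\epsilon_1$ on $B_K$, and that $|q|\leq2$ and $\Theta(q,\theta'\delta)\geq m-\xi$. Then $(q,\rho)$ is good for $\theta\delta\leq\rho\leq1$.
\end{proposition}

\begin{proof}
As above, $r(q)\leq C\delta$. If $\epsilon_1\ll\eta$, Remark \ref{rmk:fill}(3) proves the claim for $\rho\geq C\delta/\eta$.

Suppose that it fails in the remaining range along a sequence with $\xi\to0$. A subsequence of $Y_{q,\delta}$ converges to an entire current $Y_\infty$. By the same remark, the blow-down of $Y_\infty$ is a sum $\cC'$ of $m$ planes with $\bd(\cC',\cC)\leq C\epsilon_1$. Also $\Theta_{Y_\infty}(0,\theta')\geq m$. By monotonicity, $Y_\infty$ is conical outside $B_{\theta'}$, so it equals $\cC'$ there. For $\rho\geq\theta$ we get
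\[
\bd\big((Y_\infty)_{0,\rho},\cC\big)\leq C\epsilon_1+C(\theta'/\theta)^N .
\]
This is less than $\eta/2$ if $\theta'/\theta$ is small, a contradiction.
\end{proof}

\section{Vanishing to infinite order}\label{sec:order}

\subsection{The change of scale}

Put $\fs(\delta)=\delta^2\log^{1/4}(1/\delta)$ if $n=2$, and $\fs(\delta)=\delta^{5/2}$ if $n\geq3$. What matters is that
\begin{equation}\label{eq:s}
\delta^n\ll\fs(\delta)\ll\delta^2c_\delta^{1/2}\qquad\text{as }\delta\to0 .
\end{equation}

A \emph{state} is a triple $(Y,\delta,h)$ such that $\Theta(0)\geq m$, $Y$ is $\delta$-thin in $B_{10K}$ with $\delta>0$, and $h$ is a $\delta$-filling. To a state we attach the vector
\[
\bx=\big(a[h],\ \fs(\delta)+e^{-1/\epsilon}\big)\in H^2(D_4)^{mN}\oplus\R ,
\]
where $H^2$ is the Hardy space. Let $L=100K$, and let $T(a,s)=(La(\cdot/L),0)$.

\begin{lemma}\label{lem:step}
If $|D^2h|\leq\epsilon_1$ on $B_K$ and $|\bx|$ is small, then there is a state $(LY,\delta',h')$ with
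\[
\bx'=T\bx+o(|\bx|),\qquad\|\nabla h'-L\nabla h(\cdot/L)\|_{C^2(B_K)}\leq C|\bx| .
\]
The term $o(|\bx|)$ is uniform as $|\bx|\to0$.
\end{lemma}

\begin{proof}
Define $\bar\delta\geq\delta$ by $\fs(\bar\delta)=|\bx|$, and regard $h$ as a $\bar\delta$-filling. We have $\epsilon\leq1/\log(1/|\bx|)$ and $c_{\bar\delta}\leq C\log(1/|\bx|)$. With \eqref{eq:s}, this shows that $\cE\to0$ as $|\bx|\to0$.

Since $\Theta(0,\rho)\geq m$ for all $\rho$, Propositions \ref{prop:propagate} and \ref{prop:shrink} show that $LY$ is $\delta'$-thin in $B_{10K}$ with $\delta'=o(\bar\delta)$. Thus $\fs(\delta')=o(|\bx|)$.

Let $h'$ be a $\delta'$-filling. By Remark \ref{rmk:fill}(2), its gradient differs from $L\nabla h(\cdot/L)$ by $O(\bar\delta^n)=o(|\bx|)$ in $C^2$. By \eqref{eq:alip}, the same holds for the mismatches. Finally, $\epsilon'\leq\epsilon/L+C\bar\delta^n$, so $e^{-1/\epsilon'}=o(|\bx|)$.
\end{proof}

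Iterating the lemma produces an \emph{orbit} $\bx_0,\bx_1,\dots$. At each step $\sup_{B_K}|D^2h|$ increases by at most $C|\bx_k|$.

Write $\bx=\bx^{\leq l}+\bx^{>l}$, where $\bx^{\leq l}$ is the Taylor polynomial of $a$ of degree $l$. The operator $T$ multiplies $|\bx^{\leq l}|$ by at least $L^{1-l}$ and $|\bx^{>l}|$ by at most $L^{-l}$. As in \cite{MZ}, two facts follow directly.
\begin{itemize}
\item For each $l$ and $c>0$, the condition $|\bx^{\leq l}|\geq c|\bx^{>l}|$ is preserved as long as $|\bx|$ is small in terms of $l$ and $c$.
\item Along an infinite orbit with $\bx_k\to0$, the ratio $|\bx_k^{\leq l}|/|\bx_k^{>l}|$ tends to $0$ or to $\infty$.
\end{itemize}

\begin{lemma}\label{lem:zero}
Let $(Y_\nu,\delta_\nu,h_\nu)$ be states with $Y_\nu\to\cC$ on $\C^N$ and $\bx_\nu\to0$. Then $|a_\nu(0)|=o(|\bx_\nu|)$.
\end{lemma}

\begin{proof}
Suppose $|a_\nu(0)|\geq c|\bx_\nu|$. Fix $d>0$ small in terms of $c$, and run the orbit while $|\bx|\leq d$. The inequality $|a(0)|\geq c|\bx|$ persists, and $|a(0)|$ at least doubles at each step. So the Hessians stay below $o(1)+Cd/c\leq\epsilon_1$. We reach a state with $d\leq|\bx|\leq2Ld$ and $|a(0)|\geq cd$.

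By monotonicity, the density ratios at $0$ of these states tend to $m$ at every fixed radius. A subsequence therefore converges to a cone, together with a configuration $h$ satisfying \eqref{eq:fill} with $\fs(\delta)\leq2Ld$.

Since the limit is a cone, $\frac14h(2\,\cdot)$ also satisfies \eqref{eq:fill}. Its mismatch at $0$ is $\frac12a(0)$. Remark \ref{rmk:fill}(2) gives $cd\leq|a(0)|\leq C\delta^n$. For small $d$ this contradicts \eqref{eq:s}.
\end{proof}

\subsection{Accumulation forces infinite order}

\begin{proposition}\label{prop:order}
Under the first hypothesis of Theorem \ref{thm:main}, the cone $\cC$ is the unique tangent cone at $0$. After a dilation, the neck radius satisfies $\delta(u)=O(|u|^l)$ for every $l$.
\end{proposition}

\begin{proof}
Call a scale $\rho$ \emph{$\xi$-close} if $\bd(Y_{0,L\rho},\cC)\leq\xi$. At such a scale there is a state with $|\bx|=o_\xi(1)$. By \eqref{eq:fill}, every state at such a scale satisfies
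\[
\|a\|+\|\nabla h\|_{C^2(B_K)}\leq o_\xi(1)+C\delta^n .
\]
With Lemma \ref{lem:step}, this gives $|\bx_{k+1}|\leq o_\xi(1)+\frac12|\bx_k|$. So for small $\xi$, an orbit continues, with $|\bx_k|=o_\xi(1)$, as long as its scales are $\xi$-close.

\textbf{Step 1: two zeros.} Consider an orbit started at a scale much larger than $|p_\nu|$, with all intermediate scales $\xi$-close. Stop it at the scale $\rho\in[L|p_\nu|,L^2|p_\nu|)$. As $\nu\to\infty$, we have $Y_{0,\rho}\to\cC$. Also $\bx\to0$, because an increasing number of the preceding scales are $o(1)$-close.

The points $p=p_\nu/\rho$ approach the axis, by upper semicontinuity of density. So $|u(p)|\geq\frac12L^{-2}$. Translating by $-p$ and dilating by $2$ gives another state, whose vector has norm at most $C|\bx|$. Lemma \ref{lem:zero}, applied to both states, gives
\begin{equation}\label{eq:twozeros}
|a(0)|+|a(u(p))|=o(|\bx|).
\end{equation}
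In particular $|\bx^{\leq1}|<C_1|\bx^{>1}|$, where $C_1$ depends only on $L$.

We fix $\xi$ so small that the opposite inequality would be preserved along the orbit. Then $|\bx_k^{\leq1}|<C_1|\bx_k^{>1}|$ at all earlier steps. If $\xi$ is small enough, it follows that $|\bx_{k+1}^{>1}|\leq L^{-1/2}|\bx_k^{>1}|$. Therefore, up to the stopping time,
\begin{equation}\label{eq:decay}
|\bx_k|\leq CL^{-k/2}.
\end{equation}
By Lemma \ref{lem:step}, we also have $\epsilon_k\leq CL^{-k/2}$, and the Hessians $D^2h_k(0)$ are Cauchy at this rate. At the stopping time the Hessians are $o_\nu(1)$. So Remark \ref{rmk:fill}(3) shows that the $k$th current of the orbit satisfies
\begin{equation}\label{eq:close}
\bd(Y_k,\cC)\leq o_k(1)+o_\nu(1).
\end{equation}

\textbf{Step 2: uniqueness of the tangent cone.} Let $\rho_\nu$ be the largest scale, below a fixed bound, such that all scales in $[|p_\nu|,\rho_\nu]$ are $\xi$-close. Then $\rho_\nu/|p_\nu|\to\infty$.

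Suppose that $\rho_\nu\to0$ along a subsequence. Then $Y_{0,\rho_\nu}$ subconverges to a tangent cone at distance exactly $\xi$ from $\cC$. Apply \eqref{eq:close} to the orbits started at $\rho_\nu$, letting first $\nu\to\infty$ and then $k\to\infty$. This shows that the tangent cone is $\cC$, a contradiction.

Hence all sufficiently small scales are $\xi$-close. Fix one infinite orbit. Step 1 applies to it for every large $\nu$. So \eqref{eq:decay} holds for all $k$, and $Y_{0,\rho}\to\cC$ as $\rho\to0$.

\textbf{Step 3: infinite order.} Suppose that $|\bx_k^{\leq l}|/|\bx_k^{>l}|\to\infty$ for some $l$, and take the least such $l$. Then, up to $o(|\bx_k|)$, the vector $\bx_k$ is a monomial of degree $l$. This contradicts \eqref{eq:twozeros}, because $|u(p)|\geq\frac12L^{-2}$.

So all the ratios tend to zero, and $|\bx_k|$ decays faster than every exponential. The same is true of $\delta_k$. The points supplied by thinness at step $k$ are also good at all larger scales, up to a fixed one, since $Y_{0,\rho}\to\cC$. This proves the bound for $\delta(u)$.
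\end{proof}

\section{Removing the necks}\label{sec:remove}

This section proves the following statement.

\begin{proposition}\label{prop:ucp}
Suppose that $Y_{0,\rho}\to\cC$ as $\rho\to0$, and that $\delta(u)=O(|u|^l)$ for every $l$. Then $Y$ splits along an arc at $0$.
\end{proposition}

\subsection{General picture}

We use the entire function
\[
W(\zeta)=\zeta e^{(1-\zeta^2)/2},\qquad\psi(t)=-\log W(t)=\int_t^1\frac{1-x^2}{x}\,dx\quad(0<t\leq1).
\]
Its square is Szeg\H{o}'s function $ze^{1-z}$ at $z=\zeta^2$. It vanishes only at $0$, and it has critical points at $\pm1$. We have
\[
\psi(t)\geq(1-t)^2,\qquad\psi(t)\geq\log(1/t)-\tfrac12,\qquad\psi(t)\sim(1-t)^2\ \text{ as }t\to1 .
\]
Since $\psi$ is convex in $\log t$, it also satisfies $\psi(tt')\geq\psi(t)+\psi(t')$.

Let $j$ range over $j_0,2j_0,4j_0,\dots$. Put $R_{j_0}=1$ and $R_{2j}=R_j(1-2j^{-1/10})$. For large $j_0$, all $R_j\geq\frac12$. We prove by induction that
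\begin{equation}\tag{$H_j$}
\delta(u)^2\leq W(|u|/R_j)^j\qquad\text{for }|u|\leq R_j .
\end{equation}
The inductive step has three parts.
\begin{itemize}
\item[\textbf{Step 1:}] Replace the necks by small smooth sources on the sheets.
\item[\textbf{Step 2:}] Remove the sources layer by layer, and bound the mismatch by a contour integral with weight $W^{-2j}$.
\item[\textbf{Step 3:}] Use Section \ref{sec:necks} to reduce the neck radius, and repeat.
\end{itemize}

We choose constants in the following order. First comes $\Lambda$, large as required by Lemma \ref{lem:contour}. Next comes $\epsilon_*$, small in terms of $\Lambda$, $\eta$ and $\epsilon_1$. Then we take $j_0$ large. Finally we dilate $Y$ so that it is as close to $\cC$ as we wish in $B_{1000\Lambda}$, so that $(H_{j_0})$ holds, and so that $\delta(u)\leq(|u|/j_0)^{20}$ for $|u|\leq300\Lambda$. From now on, constants may depend on $\Lambda$ but not on $j$ or $j_0$.

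Assume $(H_{j'})$ for all $j'\leq j$. We write the inductive step as if $R_j=1$. In general one uses $W(\cdot/R_j)$, which changes only constants.

\subsection{Replacing the necks by sources}

Put $\lambda(u)=|u|/j'$, where $j'\leq j$ is the largest index with $|u|\leq R_{j'}(1-\frac12j'^{-1/10})$. If there is no such index, take $j'=j_0$. The function $\lambda$ has the following properties.
\begin{itemize}
\item It equals $|u|/j$ for $|u|\leq1-\frac12j^{-1/10}$.
\item It varies by a bounded factor over distances $100K\lambda$, and $\lambda(u')\leq C\lambda(u)+|u-u'|$.
\item By the induction hypotheses, $\delta(u)\leq\lambda(u)^{20}$.
\end{itemize}
Let $\delta_*(u)$ be the supremum of $\delta(u')$ over $|u'-u|\leq100K\lambda(u)$.

Outside a tube of radius $C\delta_*(u)$, the sheets are graphs of closed forms $g_i$. If $n=2$, the period of $g_i$ around the tube is constant for $u>0$ and for $u<0$, and it is $O(\delta_*(u)^2)$. Letting $u\to0$ shows that it vanishes. So in all dimensions, $g_i$ has a single-valued potential.

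For $u\neq0$, apply Proposition \ref{prop:fill} at scale $\lambda(u)$ about $q(u)$. Normalize the additive constants of these fillings to match the potentials of the $g_i$ at one point at distance $\lambda$ from the tube. Patch the fillings to these potentials by a partition of unity at scale $\lambda$. This gives a tuple $\tilde f$ on $B_{200\Lambda}$.

By \eqref{eq:fill} and Remark \ref{rmk:fill}(2), each filling $h$ at scale $\lambda=\lambda(u)$ satisfies, on the ball of radius $K\lambda$,
\begin{equation}\label{eq:patch}
|D^k(\tilde f-h)|\leq C\delta_*^n\lambda^{2-n-k}\qquad(1\leq k\leq4).
\end{equation}
The source $\sigma=F(D^2\tilde f)$ is supported within $C\lambda(u)$ of the points $\pi_iq(u)$, and
\begin{equation}\label{eq:source}
|D^k\sigma|\leq C\delta_*^n\lambda^{-n-k}\qquad(k\leq2).
\end{equation}

Thus $\sigma$ is $C^2$ across the origin, with norm $O(j_0^{-1})$. Also $|D^2\tilde f|\leq C\tau$, and $|\nabla\tilde f|$ is as small as we wish. Interior regularity, as in Step 2 of Proposition \ref{prop:fill}, and Schauder estimates give
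\begin{equation}\label{eq:global}
\|\nabla\tilde f\|_{C^{2,1/2}(B_{100\Lambda})}\leq\epsilon_*/4 .
\end{equation}

Now put $t_k=(1-j^{-1/10})e^{-k/j}$. Let $\chi_k(u)$ be an even cutoff at scale $t_k/j$, equal to one for $|u|\leq t_k$ and to zero for $|u|\geq t_{k-1}$. The implicit function theorem gives solutions of
\[
F(D^2f_k)=(1-\chi_k)\sigma\ \text{ in }B_{100\Lambda},\qquad f_k=\tilde f\ \text{ on }\partial B_{100\Lambda},
\]
with $\|f_k-\tilde f\|_{C^{2,1/2}}\leq C\|\chi_k\sigma\|_{C^{1/2}}$. We allow negative $k$ as long as $t_k\leq1-\frac23j^{-1/10}$.

The tuple $f_k$ has no sources in $\{|u|<t_k\}$, so Corollary \ref{cor:rhombus} applies to $a^k=a[f_k]$. The linear operators that occur below have uniformly H\"older coefficients. Their Green functions therefore satisfy
\begin{equation}\label{eq:green}
|\nabla_xG(x,x')|\leq C|x-x'|^{-n}.
\end{equation}

\begin{lemma}\label{lem:flat}
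Every derivative of $a^k$ at $0$ tends to zero as $k\to\infty$.
\end{lemma}

\begin{proof}
The function $a^k$ is holomorphic and bounded on $D_{t_k/4}$. On the real diameter,
\[
|a^k(u)|\leq C\delta_*(u)+C\|\chi_k\sigma\|_{C^{1/2}}=O(t_k^l)
\]
for every $l$, by Remark \ref{rmk:fill}(1), \eqref{eq:patch} and \eqref{eq:source}. The two-constants theorem gives the same decay on $D_{t_k/8}$. Now apply Cauchy's estimates.
\end{proof}

\subsection{The effect of one layer}

For a constant $A\geq A_0:=e^{4j\psi(t_0)}$, put
\[
b(u)=A|u|^{1/2}W(|u|)^{2j}.
\]
In this subsection and the next two we assume that
\begin{equation}\label{eq:barrier}
\delta(u)^2\leq b(u)\qquad\text{for }|u|\leq1 .
\end{equation}
This holds for some finite $A$, because $\delta$ vanishes to infinite order. All estimates will be independent of $A$. Note that $b$ is increasing in $|u|$, and that it changes by a bounded factor over distances $O(|u|/j)$.

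For $\kappa\geq0$, let $\Gamma(t',\kappa)$ be the boundary of
\[
\Big\{\zeta=w+is:\ |s|\leq4t',\ \ |w|\leq t'-\tfrac2\Lambda(|s|-\kappa)_+\Big\}.
\]
Below we use the following notation for $k\geq0$:
\[
t=t_k,\qquad\lambda=t/j,\qquad\ell=t(1-t),\qquad C_1\lambda\leq t-t'\leq C_2\lambda .
\]
Here $C_1$ is a large constant, and $C_2$ is any fixed larger one. Observe that $\lambda\ll\ell$.

\begin{lemma}\label{lem:layer}
There is $c_1>0$, independent of $\Lambda$, such that $a^{k+1}-a^k=\Delta_k+E_k$, where:
\begin{enumerate}
\item $E_k$ is holomorphic on and inside $\Gamma(t',0)$, and $|E_k|\leq\lambda^{-C}b(t)e^{-j\psi(t)/2}$.
\item $\Delta_k=0$ if $n\geq3$. If $n=2$, then $\Delta_k$ is holomorphic on and inside $\Gamma(t',c_1\ell)$, and
\[
\oint_{\Gamma(t',c_1\ell)}|\Delta_k|\,|d\zeta|\leq Cb(t).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $k'<k$ with $t_{k'}=t+\ell/10+O(\lambda)$. The integral formula for $\psi$ gives $\psi(t_{k'})\geq\frac12\psi(t)$. Put $\sigma_k=(\chi_k-\chi_{k+1})\sigma$ and $\sigma'=(\chi_{k'}-\chi_k)\sigma$. For complex $z_1,z_2$, let $f(z_1,z_2)$ solve the Dirichlet problem with source
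\[
(1-\chi_{k'})\sigma+z_1\sigma'+z_2\sigma_k .
\]
Then $f(0,0)=f_{k'}$, $f(1,0)=f_k$ and $f(1,1)=f_{k+1}$.

\textbf{Step 1: the error term.} By \eqref{eq:source}, $(H_j)$ and \eqref{eq:barrier},
\[
\|\sigma'\|_{C^{1/2}}+\|\sigma_k\|_{C^{1/2}}\leq\lambda^{-C}e^{-j\psi(t)/2},\qquad
\|\sigma_k\|_{C^{1/2}}\leq\lambda^{-C}b(t)e^{-(n-2)j\psi(t)/2}.
\]
By Corollary \ref{cor:rhombus}, the function $\Phi(z_1,z_2)=a[f(z_1,z_2)]$ is holomorphic and bounded for
\[
\zeta\in\cR(t'),\qquad|z_1|\,\|\sigma'\|_{C^{1/2}}\leq\lambda^2,\qquad|z_2|\,\|\sigma_k\|_{C^{1/2}}\leq\lambda^2 .
\]
The rhombus $\cR(t')$ contains $\Gamma(t',0)$. We put $\Delta_k=\partial_{z_2}\Phi(0,0)$ if $n=2$, and $\Delta_k=0$ otherwise. Cauchy's estimates in $(z_1,z_2)$ prove (1).

\textbf{Step 2: the linear term away from $\pm t$.} Let $n=2$. Then $\Delta_k=Da[f_{k'}]\phi$, where $\cL\phi=\sigma_k$ with zero boundary values, and $\cL$ is the linearization at $f_{k'}$. By \eqref{eq:source}, $\int|\sigma_k|\leq Cb(t)\lambda$. Corollary \ref{cor:rhombus} and \eqref{eq:green} therefore give
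\begin{equation}\label{eq:kernel}
|\Delta_k(\zeta)|\leq\frac{Cb(t)\lambda}{(\lambda+|\im\zeta|)^2}
\end{equation}
for $\zeta\in\cR(t')$.

\textbf{Step 3: the linear term near $\pm t$.} We treat $+t$ and work on one sheet. Let $\gamma$ be the axis of $f_{k'}$, and put $x_0=\pi_i\gamma(t)$. Since $|\nabla f_{k'}-\nabla\tilde f|\ll\lambda$, the part $\sigma_k^+$ of $\sigma_k$ in $\{u>0\}$ is supported in $B_{C\lambda}(x_0)$.

The tuple $f_{k'}$ has no sources in $B_{\ell/20}(x_0)$. So the coefficients of $\cL$ are holomorphic, and close to the identity, on a complex ball of radius $c\ell$ about $x_0$.

We use Hadamard's fundamental solution for an analytic elliptic operator in odd dimension \cite[Book II, Ch.~III]{Had}. In dimension three it has the form
\[
G_0(x,x')=U(x,x')\,S(x,x')^{-1/2},
\]
where $U$ and $S$ are holomorphic near the diagonal, and $S$ is the squared geodesic distance of the principal part. The radius of holomorphy and the bounds depend only on those of the coefficients. After scaling, on a complex ball of radius $c'\ell$ we have $|U|+\ell|DU|\leq C$ and
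\[
S(x,x')=\sum_{p,q} S_{pq}(x,x')(x-x')_p(x-x')_q ,
\]
with $(S_{pq})$ close to the identity.

Take $x=\pi_i\gamma(\zeta)$ and $x'\in\operatorname{spt}\sigma_k^+$. Then $x-x'=(\zeta-t)(e+O(\epsilon_*))+O(\lambda)$. If $C_1$ is large and $c_1$ is small, then $S/(\zeta-t)^2$ is close to $1$ on the annulus
\[
C_1\lambda\leq|\zeta-t|\leq4c_1\ell .
\]
So $S^{1/2}$ continues from the real points to the left of $t$ to a single-valued function on this annulus, and $|\nabla_xG_0|\leq C|\zeta-t|^{-2}$ there.

The difference $\phi-\int G_0(\cdot,x')\sigma_k^+(x')\,dx'$ solves the homogeneous equation on a real ball of radius $c'\ell$. By \eqref{eq:green}, the mean of the length of its gradient is $O(b(t)\lambda/\ell^2)$. Interior analyticity extends this bound to the complex points $\pi_i\gamma(\zeta)$ with $|\zeta-t|\leq4c_1\ell$, after reducing $c_1$. Hence $\Delta_k$ continues to the left half of the annulus, and satisfies \eqref{eq:kernel} there.

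The region bounded by $\Gamma(t',c_1\ell)$ lies in $\cR(t')$ where $|\im\zeta|\geq2c_1\ell$. The rest of it lies in the union of $\cR(t')$ and the two half annuli at $\pm t$. Integrating \eqref{eq:kernel} proves (2).
\end{proof}

The critical points of $W$ are used in the next lemma. They make the cost of tilting the contour small compared with $\psi(t)$, even when $t$ is close to $1$.

\begin{lemma}\label{lem:contour}
If $\Lambda$ is large, then
\[
|W|\geq W(t')\ \text{ on }\Gamma(t',c_1\ell),\qquad|W|\geq W(t')e^{-\psi(t)/8}\ \text{ on }\Gamma(t',0).
\]
\end{lemma}

\begin{proof}
On the horizontal sides, $|W|\geq4W(t')$. On the other sides, write $\zeta=\pm w+is$ with $t'/2\leq w\leq t'$. Then
\[
\log|W(\zeta)|-\log W(w)=\tfrac12\log(1+s^2/w^2)+\tfrac12s^2\geq cs^2/t^2,
\]
and
\[
\log W(t')-\log W(w)\leq Ct^{-2}\big(\ell+(t'-w)\big)(t'-w),
\]
where $c$ and $C$ are absolute constants.

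On $\Gamma(t',c_1\ell)$, we have $w<t'$ only if $|s|\geq c_1\ell$. So the second expression is at most $Cs^2/(c_1\Lambda t^2)$, which is less than the first.

On $\Gamma(t',0)$, we have $t'-w=2|s|/\Lambda$. Minimizing over $s$, the net loss is at most $C\ell^2/(\Lambda t)^2\leq C\psi(t)/\Lambda^2$.
\end{proof}

\subsection{Estimating the mismatch}

\begin{proposition}\label{prop:mismatch}
Let $0<u\leq1-\frac65j^{-1/10}$ and $\lambda=u/j$. There is an index $k_*$ with $u+K\lambda\leq t_{k_*}\leq u+C\lambda$ such that
\[
|a^{k_*}(\zeta_0)|\leq\kappa_j\,\frac{b(u)}{\lambda}\qquad\text{for }|\zeta_0-u|\leq5\lambda .
\]
Here $\kappa_j=C\log j$ if $n=2$, and $\kappa_j=C/j$ if $n\geq3$. The same holds at $-u$.
\end{proposition}

\begin{proof}
For a function $\Phi$ holomorphic inside a contour $\Gamma$ about $0$, put
\[
I_\Gamma[\Phi]=\frac1{2\pi i}\oint_\Gamma\Phi(\zeta)\Big(\frac{W(\zeta_0)}{W(\zeta)}\Big)^{2j}\frac{d\zeta}{\zeta-\zeta_0}.
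\]
Let $\operatorname{Res}[\Phi]$ be the residue of the integrand at $0$. It is a linear function of finitely many derivatives of $\Phi$ at $0$. We have $I_\Gamma[\Phi]=\operatorname{Res}[\Phi]+\Phi(\zeta_0)$ if $\Gamma$ encloses $\zeta_0$, and $I_\Gamma[\Phi]=\operatorname{Res}[\Phi]$ otherwise.

Choose $k_*$ and the numbers $t'=t_k'$ of Lemma \ref{lem:layer} so that
\[
t_k'\geq u+10\lambda\ \text{ for }k<k_*,\qquad t_k'\leq u-10\lambda\ \text{ for }k\geq k_* .
\]
This is possible with a fixed $C_2$. Both contours of the $k$th layer then lie at distance at least $c(\lambda+|u-t_k|)$ from $\zeta_0$. They enclose $\zeta_0$ exactly when $k<k_*$.

We integrate $a^0$ over $\Gamma(t_0',0)$, and $\Delta_k$ and $E_k$ over their own contours. The sum telescopes: for $l>k_*$,
\[
I[a^0]+\sum_{k=0}^{l-1}\big(I[\Delta_k]+I[E_k]\big)=a^{k_*}(\zeta_0)+\operatorname{Res}[a^l].
\]
The last term tends to zero as $l\to\infty$, by Lemma \ref{lem:flat}.

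We have $|W(\zeta_0)|^{2j}\leq CW(u)^{2j}$ and $W(t_k')^{2j}\geq cW(t_k)^{2j}$. Since $j\psi(t_k)\geq j^{4/5}$ and $\psi(t_k)\geq\log(1/t_k)-\frac12$, we also have
\[
(j/t_k)^Ce^{-j\psi(t_k)/4}\leq j^{-2}.
\]
Lemmas \ref{lem:layer} and \ref{lem:contour} now give
\[
|I[\Delta_k]|+j^2|I[E_k]|\leq CA\,W(u)^{2j}\,\frac{t_k^{1/2}}{\lambda+|u-t_k|}.
\]
Moreover,
\[
\sum_{k\geq0}\frac{t_k^{1/2}}{\lambda+|u-t_k|}\leq Cj\int_0^1\frac{t^{-1/2}\,dt}{\lambda+|u-t|}\leq C\,\frac{u^{1/2}}{\lambda}\log j .
\]
Finally, $|a^0|\leq C$ and $A\geq e^{4j\psi(t_0)}$, so
\[
|I[a^0]|\leq Cj\,W(u)^{2j}e^{3j\psi(t_0)}\leq j^{-1}b(u)/\lambda .
\]
Adding these bounds proves the proposition.
\end{proof}

\subsection{Reducing the neck radius}

\begin{proposition}\label{prop:improve}
If \eqref{eq:barrier} holds with $A\geq A_0$, then $\delta(u)^2\leq\frac12b(u)$ for $|u|\leq1$.
\end{proposition}

\begin{proof}
By symmetry, consider $u_*>0$. If $\frac12b(u_*)\geq W(u_*)^j$, the claim follows from $(H_j)$. So assume that
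\begin{equation}\label{eq:touch}
b(u_*)<2W(u_*)^j .
\end{equation}
Since $A\geq A_0$, this forces $\psi(u_*)\geq3\psi(t_0)$. Hence $u_*\leq1-\frac32j^{-1/10}$.

Let $u_0=u_*(1-j^{-4/5})$. Choose $\bar\delta=C_3b(u_*)^{1/2}$, with $C_3$ a fixed constant, so that $\delta_*(u)\leq\bar\delta$ for $|u|\leq u_*+C\lambda(u_*)$. Let $\theta'$ and $\xi$ be given by Proposition \ref{prop:shrink} for $\theta=1/(2C_3)$.

\textbf{Step 1: the starting density.} We have $\psi(u_0)-\psi(u_*)\geq j^{-9/10}$. So
\[
\delta_*(u_0)/\bar\delta\leq Ce^{-j^{1/10}} .
\]
By \eqref{eq:touch}, $\bar\delta\ll\lambda(u_0)$. Apply Remark \ref{rmk:fill}(3) to a $\delta_*(u_0)$-filling at scale $\lambda(u_0)$. It gives
\[
\Theta(q(u_0),\theta'\bar\delta)\geq m-\xi/2
\]
when $j_0$ is large.

\textbf{Step 2: the error per unit length.} Let $u\in[u_0,u_*]$ and $\lambda=\lambda(u)$. Let $h$ be a filling at scale $\lambda$ about $q(u)$. After dilation by $\lambda^{-1}$, we regard it as a $\hat\delta$-filling, where $\hat\delta=\bar\delta/\lambda$. By \eqref{eq:touch} and $A\geq1$,
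\[
cj^{4/5}\leq\log(1/\hat\delta)\leq Cj\log(2/u).
\]

The difference $\tilde f-f_{k_*}$ solves a linear equation with source $\chi_{k_*}\sigma$. By \eqref{eq:source}, this source has mass at most $C\bar\delta^n$ per unit length. So \eqref{eq:green} gives
\[
|\nabla\tilde f-\nabla f_{k_*}|\leq C\bar\delta^n\lambda^{1-n}
\]
on the ball of radius $K\lambda$. Combine this with \eqref{eq:patch}, \eqref{eq:alip}, \eqref{eq:global} and Proposition \ref{prop:mismatch}. The dilated filling satisfies
\[
\alpha\leq C\kappa_j\hat\delta^2+C\hat\delta^n,\qquad\epsilon\leq Cu/j+C\hat\delta^n,\qquad|D^2h|\leq\epsilon_1 .
\]
Substituting in \eqref{eq:E} gives, in every dimension,
\[
\cE\leq Cj^{-2/5}\log j .
\]

\textbf{Step 3: propagation.} We can pass from $u_0$ to $u_*$ in $O(j^{1/5})$ steps of length $\lambda$. By Proposition \ref{prop:propagate}, the total loss of density at radius $\theta'\bar\delta$ is at most $Cj^{-1/5}\log j$, which is less than $\xi/2$. So the slice $u_*$ contains a point $q$ with $\Theta(q,\theta'\bar\delta)\geq m-\xi$. By Proposition \ref{prop:shrink}, the pair $(q,\rho)$ is good for $\theta\bar\delta\leq\rho\leq\lambda(u_*)$.

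It remains to treat $\lambda(u_*)\leq\rho\leq1$. In $B_{10\rho}(q)$ we have $\delta_*\leq C\lambda^{20}\leq C\rho/j_0$. Outside a tube of this radius, $Y$ lies within the same distance of the graphs of $\nabla\tilde f$. These graphs pass within $C\rho/j_0$ of $q$. By \eqref{eq:global},
\[
\bd(Y_{q,\rho},\cC)\leq C(\epsilon_*+j_0^{-1})\leq\eta .
\]
Hence $\delta(u_*)\leq\theta\bar\delta=\frac12b(u_*)^{1/2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ucp}]
Starting from a finite $A$, we apply Proposition \ref{prop:improve} finitely many times and obtain \eqref{eq:barrier} with $A=A_0$. Let $R=1-2j^{-1/10}$, so that $\psi(R)\geq2\psi(t_0)$. For $|u|\leq R$,
\[
\delta(u)^2\leq e^{4j\psi(t_0)-2j\psi(|u|)}\leq e^{-2j\psi(|u|/R)}.
\]
This is $(H_{2j})$, so the induction is complete.

Letting $j\to\infty$ gives $\delta(u)=0$ for $|u|<\frac12$. Proposition \ref{prop:fill} with $\delta=0$ shows that near $0$ the current is the sum of the sheets of a configuration with $a\equiv0$. Its axis is real-analytic and lies on every sheet. By transversality in each slice, two sheets have no other common points near $0$.
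\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Combine Propositions \ref{prop:order} and \ref{prop:ucp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:3folds}]
Let $x\in\sing Y\setminus\mathcal B$, and translate so that $x=0$. Suppose there are $p_\nu\to0$, $p_\nu\neq0$, with $\Theta(p_\nu)\geq\Theta(0)$.

A subsequence of $|p_\nu|^{-1}Y$ converges to a cone of multiplicity one. This cone has a point other than its vertex with maximal density, so it is invariant along a line. After a rotation in $SU(3)$, the line is the axis. By \eqref{eq:tilt} and homogeneity, the coordinate $v$ vanishes on the cone. So the cone is $C\times\R$, where $C\subset\C^2$ is a special Lagrangian cone.

After hyperk\"ahler rotation, $C$ is a complex cone, hence a union of $m=\Theta(0)$ distinct complex lines. These are pairwise transverse, and $m\geq2$ by Allard's theorem. By Theorem \ref{thm:main}, $Y$ splits along an arc at $0$.

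So every other point of $\sing Y\setminus\mathcal B$ is a strict local maximum of $\Theta$. A function on a subset of Euclidean space has only countably many strict local maxima. Near a splitting point the singular set is the arc itself, and this arc avoids $\mathcal B$. Countably many such neighborhoods cover all the splitting points.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:pair}]
By Li's theorem \cite[Theorem 1.2 and Example 1.3]{Li}, a pair of planes meeting along a line is the unique tangent cone of a multiplicity-one special Lagrangian current in $\C^3$ as soon as it is one of them. So Theorem \ref{thm:main} applies.

If $Y$ does not split at $0$, then $\Theta<2$ on a punctured neighborhood of $0$. That neighborhood contains no point of $\mathcal B$ and no splitting point. Its singular set is countable by Theorem \ref{thm:3folds}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sucp}]
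Fix $l\geq2$, and let $q$ be the point of the common curve in the slice $u$. As $u\to0$, the pair $(q,\rho)$ is good for all $\rho\geq|u|^{1/2}$ up to a fixed scale, and $Y_{q,|u|^{1/2}}\to\cC$. This follows from uniqueness of the tangent cone.

For $|u|^{l-1}\leq\rho\leq|u|^{1/2}$, the currents $Y_{q,\rho}$ have locally bounded mass, and their supports lie in an $o(1)$-neighborhood of $\cC$. By compactness and the constancy theorem, each is $o(1)$-close to $\sum_ik_i[\Pi_i]$ for some integers $k_i$. By continuity in $\rho$, all $k_i=1$. Thus, after a dilation, $\delta(u)=O(|u|^{l-1})$, and Proposition \ref{prop:ucp} applies.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:ext}}\label{app}

In the imaginary $u$-direction, the equation becomes a small perturbation of the wave equation. We solve it with a slowly decreasing radius of analyticity. This is a standard form of the Cauchy--Kovalevskaya argument; compare \cite{AM}.

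By interior analyticity, $h$ is holomorphic in a complex neighborhood of uniform width of $\{|y|\leq9\Lambda,\ |u|\leq\frac12\}$, with $|D^2h|\leq C\epsilon$ there. The function $F$ is affine in $h_{uu}$. So for $u_0$ in a small complex disc, $H(y,s)=h(y,u_0+is)$ satisfies
\[
H_{ss}-\Delta_yH=Q_1(U),\qquad U=(D_y^2H,D_yH_s),
\]
where $Q_1$ is analytic and vanishes to second order at $0$.

Take $\rho_0$ small, and put $\kappa=\rho_0/(6\Lambda)$ and $\rho(s)=\rho_0-\kappa s$. For $0\leq s\leq3\Lambda$, define
\[
\|U\|_s=\sum_{\mathbf k}\frac{\rho(s)^{|\mathbf k|}}{\mathbf k!}\,\|\partial_y^{\mathbf k}U(\cdot,s)\|_{W^{n,2}(B_{8\Lambda-s})}.
\]
Up to a uniform constant these are algebra norms, and $\|U\|_0\leq C\epsilon$.

Suppose $H_{ss}-\Delta_yH=f$. Apply the energy inequality on a light cone to each $y$-derivative of $H$, and sum. The decrease of $\rho(s)$ gains one derivative, and we obtain
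\[
\sup_s\|U\|_s+\kappa\int_0^{3\Lambda}\|\nabla_yU\|_s\,ds\leq C\|U\|_0+C\int_0^{3\Lambda}\|\nabla_yf\|_s\,ds .
\]
For small $U$ we have $\|\nabla_yQ_1(U)\|_s\leq C\|U\|_s\|\nabla_yU\|_s$, with the corresponding bound for differences. If $\epsilon$ is small in terms of $\Lambda$, the Picard iteration is therefore a contraction in the norm on the left. It gives a unique small solution for $0\leq s\leq3\Lambda$. Negative $s$ is treated in the same way.

The solution is holomorphic in $u_0$, and in $y$ for $|y|<c$. By uniqueness it depends on $u_0$ and $s$ only through $u_0+is$. So it is the required continuation, and the equation bounds $h_{uu}$.

For the linearized equation, the forcing term is $Q_1'(U)\dot U$. Its gradient is bounded by
\[
C\|U\|_s\|\nabla_y\dot U\|_s+C\|\nabla_yU\|_s\|\dot U\|_s ,
\]
and both terms are absorbed in the same way. Integrating the second derivatives gives the bound for $\nabla\phi$. \qed

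\begin{thebibliography}{Sim23}

\bibitem[Alm00]{Alm} F. J. Almgren, Jr., \emph{Almgren's big regularity paper}, World Scientific, 2000.

\bibitem[AM84]{AM} S. Alinhac and G. M\'etivier, \emph{Propagation de l'analyticit\'e des solutions de syst\`emes hyperboliques non-lin\'eaires}, Invent. Math. 75 (1984).

\bibitem[Bro86]{Bro} J. E. Brothers (ed.), \emph{Some open problems in geometric measure theory and its applications}, Proc. Sympos. Pure Math. 44, 1986.

\bibitem[CL23]{CL} T. C. Collins and Y. Li, \emph{Uniqueness of some cylindrical tangent cones to special Lagrangians}, Geom. Funct. Anal. 33 (2023).

\bibitem[Had23]{Had} J. Hadamard, \emph{Lectures on Cauchy's problem in linear partial differential equations}, Yale University Press, 1923.

\bibitem[HL82]{HL} R. Harvey and H. B. Lawson, Jr., \emph{Calibrated geometries}, Acta Math. 148 (1982).

\bibitem[HS26]{HS} A. Halavati and L. Spolaor, \emph{On cylindrical singularities of minimal hypersurfaces}, arXiv:2610.10754.

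\bibitem[Joy05]{Joy} D. Joyce, \emph{$U(1)$-invariant special Lagrangian $3$-folds. III. Properties of singular solutions}, Adv. Math. 192 (2005), arXiv:math/0204343.

\bibitem[Li26]{Li} Y. Li, \emph{Uniqueness of tangent cones with immersed special Legendrian links}, arXiv:2610.10790.

\bibitem[Liu21]{Liu} Z. Liu, \emph{On a conjecture of Almgren: area-minimizing submanifolds with fractal singularities}, arXiv:2110.13137.

\bibitem[Mor58]{Mor} C. B. Morrey, Jr., \emph{On the analyticity of the solutions of analytic non-linear elliptic systems of partial differential equations. I}, Amer. J. Math. 80 (1958).

\bibitem[MP26]{MP} R. Mazzeo and G. J. Parker, \emph{Nonproduct minimal submanifolds with cylindrical tangent cones}, arXiv:2610.20862.

\bibitem[MZ98]{MZ} F. Merle and H. Zaag, \emph{Optimal estimates for blowup rate and behavior for nonlinear heat equations}, Comm. Pure Appl. Math. 51 (1998).

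\bibitem[Pee66]{Pee} J. Peetre, \emph{On convolution operators leaving $L^{p,\lambda}$ spaces invariant}, Ann. Mat. Pura Appl. 72 (1966).

\bibitem[Sim83]{Sim83} L. Simon, \emph{Lectures on geometric measure theory}, Australian National University, 1983.

\bibitem[Sim23]{Sim23} L. Simon, \emph{Stable minimal hypersurfaces in $\R^{N+1+\ell}$ with singular set an arbitrary closed $K\subset\{0\}\times\R^\ell$}, Ann. of Math. 197 (2023).

\bibitem[Sz\'e21]{Sze} G. Sz\'ekelyhidi, \emph{Minimal hypersurfaces with cylindrical tangent cones}, arXiv:2107.14786.

\bibitem[Ye26a]{Ye1} G. Ye, \emph{Special Lagrangians with cylindrical tangent cones}, arXiv:2604.21114.

\bibitem[Ye26b]{Ye2} G. Ye, \emph{Regularity of exact special Lagrangians near stable cylindrical cones}, arXiv:2612.10329.

\end{thebibliography}

\end{document}
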